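\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\PD}{\mathrm{PD}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Poisson-Dirichlet law in random wire models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Benassi and Ueltschi on loop correlations in the
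random wire model of the XY spin system, in dimensions three and higher. The
result holds for each set partition and at every coupling; until now only the
total probability of the even partitions was known. For the wire models of
all $O(N)$ spin systems on the torus, $N\geq2$, we prove that the normalised
lengths of the macroscopic loops converge to $\PD(\frac N2)$. Both results
come from a theorem for arbitrary loop weight $\alpha>0$: if a
translation-invariant limit has infinitely many infinite paths, then the
loops group these paths according to the Ewens law of parameter
$\frac\alpha2$.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Many spin and particle systems can be rewritten as gases of interacting
closed paths. In three or more dimensions their ordered phases should contain
loops whose length is a positive fraction of the volume. Goldschmidt,
Ueltschi, and Windridge \cite{GUW} predicted that these loops share their
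total length according to a Poisson-Dirichlet law, whatever the microscopic
details of the model.

The prediction is a theorem on the complete graph \cite{Sch,BKLM}, for
spatial permutations whose positions can be integrated out \cite{BeU,EP}, and
for directed permutations on asymmetric tori \cite{HH}. For loops that
interact locally on a cubic lattice, the known results mostly concern
existence. Quitmann and Taggi \cite{QT} obtained macroscopic loops in a class
that includes the loop representations of all $O(N)$ spin systems, $N\geq2$;
see \cite{KTW} for dimers and lattice permutations, and \cite{ElS} for
infinite cycles in the interchange process.

The closest result on the joint law is due to Benassi and Ueltschi \cite{BU}.
They introduced the random wire models and conjectured that distant points
are connected as in a sample from $\PD(\frac\alpha2)$, where $\alpha$ is the
loop weight. In the XY case, and wherever the pressure is differentiable,
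they proved that the event that every loop contains an even number of the
points has the conjectured probability. This gives one number for each even
number of points. It leaves open, for instance, the probability that three
points lie on one loop.

Our aim is to obtain the whole law. For the XY wire model we compute the
probability of each partition, at every coupling (Theorem~\ref{thm XY}). For
the $O(N)$ wire models on the torus, $N\geq2$, we show that the macroscopic
loop lengths follow $\PD(\frac N2)$ (Theorem~\ref{thm lengths}). The main
step is Theorem~\ref{thm general}, which holds for all $\alpha>0$ and uses no
spins. Seen from a fixed point, the long loops break into infinite paths, and
the theorem gives the law of their reassembly.

The method draws on several earlier ideas. Split-merge invariance is the
mechanism proposed in \cite{GUW,BU}; see also \cite{Sch,DMZZ}. To use it one
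must know that long loops are well mixed. We derive this from a form of the
indistinguishability property of Lyons and Schramm \cite{LS}. For infinite
paths, such ergodic properties go back to Quas \cite{Qua}, and El Alami,
Pete, and Tim\'ar \cite{EPT} prove them in general by grafting a branch of
one path onto another. We need to graft while conditioning on connections at
infinity, which a graft appears to change. An entropy estimate, in the spirit
of the work of den Hollander and Steif on tails of Markov fields \cite{dHS},
shows that this is legitimate. For the spin models we add a four-point
identity, the infrared bound \cite{FSS}, and Ginibre's inequality \cite{Gin}.

Some parts of the conjectures in \cite{BU} remain open. For general
parameters we do not prove that infinitely many infinite paths occur. Our
theorem on lengths requires periodic boundary conditions. The total density
of macroscopic loops is shown to be deterministic only for $N=2$, outside a
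countable set of couplings.

Section~\ref{sec not} lists the notation. Sections~\ref{sec setting} and
\ref{sec PD} describe the model and the Poisson-Dirichlet correlations, and
Section~\ref{sec results} states the results. The general theorem is proved
in Section~\ref{sec strands}. Section~\ref{sec spins} collects the
information coming from spins, and Section~\ref{sec proofs} proves the other
two theorems.

\section{Notation}
\label{sec not}

The following symbols are used throughout; full definitions come later.
\begin{itemize}
\item $d\geq3$; $\Lambda_L=\{-L,\dots,L\}^d$ is the box and
$\T_L=(\Z/2L\Z)^d$ is the torus, both with nearest-neighbour edges.
\item $w$ is a wire configuration, $m_e$ is its number of links on the edge
$e$, and $n_x$ is its number of pairs at the site $x$.
\item A strand is a bi-infinite path of $w$; $\tilde n_x$ counts the pairs at
$x$ that lie on strands, and $\rho$ is the spatial average of $\tilde n_x$.
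\item $\sim$ is the relation ``on the same loop'', or its infinite-volume
limit.
\item $\alpha$ is the loop weight, $\theta=\frac\alpha2$, and $M_\theta$ is
the Ewens law on set partitions.
\item $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $\ell^2$, and $p^\downarrow$ is
the decreasing rearrangement of $p$.
\item $H(\cdot\,|\,\cdot)$ is conditional Shannon entropy, and
$\langle\cdot\rangle$ is a spin expectation.
\end{itemize}

\section{Setting}
\label{sec setting}

\subsection{The random wire model}

We recall the model of \cite{BU}. A {\bf wire configuration} $w$ places $m_e$
labelled links $(e,1),\dots,(e,m_e)$ on each edge $e$, and divides the links
touching each site $x$ into $n_x$ pairs. Let $w_x$ denote this set of pairs.
We number them $(x,1),\dots,(x,n_x)$ by a rule that depends only on $w_x$ and
is the same at every site. On a finite graph the links join into
$\lambda(w)$ loops. The length of a loop is its number of links, which is
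also its number of pairs. The probability of $w$ on the graph $G$ is
\begin{equation}
\P_G(w)=\frac1{Z_G}\,\alpha^{\lambda(w)}\prod_e\frac{J^{m_e}}{m_e!}
\prod_x\e^{-U(n_x)}.
\end{equation}
We always assume that $\alpha,J>0$, that $U$ is real-valued with $U(0)=0$,
and that $(2n-1)!!\,\e^{-U(n)}\leq C^n$ for some $C$. The {\bf $O(N)$ wire
model} is the case
\begin{equation}
\alpha=N,\qquad \e^{-U(n)}=\Gamma(\tfrac N2)/\Gamma(n+\tfrac N2).
\end{equation}
For $N=2$ we call it the XY wire model.

\subsection{Limit states}

On $\Z^d$ the links join into {\bf wires}. A wire is either a finite loop or
a bi-infinite path, which we call a {\bf strand}.

Let $D$ be a finite box. A {\bf pattern} is a possible value of
$w_D=(w_x)_{x\in D}$. A link is an outer link if it has an endpoint outside
$D$, and a boundary link if it has exactly one. Two patterns are
\emph{compatible} if they have the same boundary links. Following the wires
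through $D$ defines a matching $\sigma_D$ of the boundary links.

In finite volume, write $a\sim b$ if the links $a,b$ lie on the same loop. A
{\bf limit state} is a subsequential limit in law, in the product topology,
of $(w,\sim)$ under $g_L\P_{\Lambda_L}$ or $g_L\P_{\T_L}$. Here $g_L$ is a
positive probability density. We require that $g_L(w')/g_L(w)\to1$,
uniformly in $w$, whenever $w'$ is obtained by replacing a fixed pattern with
a fixed compatible one. Except at one point in Section~\ref{sec proofs}, we
take $g_L=1$.

In a limit state $\sim$ is an equivalence relation on links. Each finite loop
is a class, and the other classes are unions of strands. Give the classes $B$
independent uniform signs $c_B=\pm1$, and let $c_a$ be the sign of the class
of a link or pair $a$. The state is {\bf regular} if the law of $(w,c)$ is
translation invariant and $\E[m_e\log m_e]<\infty$ for all $e$. We do not
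require translation invariance of $(w,\sim)$, since it is not known in
advance for free boundary conditions.

Let $X$ be a set partition of $\{1,\dots,k\}$ with 1 and 2 in the same block.
We write $X'\prec X$ if $X'$ is obtained by cutting this block in two parts,
one containing 1 and the other containing 2.

\begin{proposition}
\label{prop basic}
Every limit state has properties {\rm(a)--(c)}.
\begin{itemize}
\item[(a)] For compatible patterns $\eta,\eta'$ there is $C<\infty$ such that
\[
\P(w_D=\eta,\ w_{D^c}\in\cdot\,)\leq C\,\P(w_D=\eta',\ w_{D^c}\in\cdot\,).
\]
\item[(b)] Let $\sim_D$ be the restriction of $\sim$ to outer links. Given
$\sigma_D$, the pattern $w_D$ is independent of $(w_{D^c},\sim_D)$.
\item[(c)] Fix four links at a site $x$, and links $a_3,\dots,a_k$. Let
$E\in\sigma(w)$ be an event on which all these links are present and the
first four form two pairs at $x$. Assume that $E$ is invariant under
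re-pairing these four links among themselves. Take one link $a_1,a_2$ from
each of the two pairs, and let $\mathcal X$ be the partition of
$\{1,\dots,k\}$ induced by $\sim$. If 1 and 2 share a block of $X$, then
\[
\sum_{X'\prec X}\P(E,\ \mathcal X=X')=\tfrac\alpha2\,\P(E,\ \mathcal X=X).
\]
\end{itemize}
Moreover $\sup_L\E_{\T_L}[m_e\log m_e]<\infty$. Hence limit states of
$\P_{\T_L}$ exist and are regular.
\end{proposition}

\begin{proof}
It suffices to consider cylinder events, for which we can pass to the limit
from finite volume. Replacing $\eta$ by $\eta'$ changes $\lambda$ by a
bounded amount, which gives (a). If the two patterns have the same
$\sigma_D$, the replacement preserves $\sim_D$ and the number of loops with
an outer link. The ratio of weights then depends on $\eta,\eta'$ only, which
gives (b).

For (c), cut the two pairs at $x$. The four loose ends are joined by two
arcs. One of the three pairings closes each arc on itself, and the other two
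join the arcs into a single loop. Their weights are in the ratio
$\alpha:1:1$. The first has $\mathcal X\prec X$ exactly when the other two
have $\mathcal X=X$.

Finally, $Z_{\T_L}\geq1$ and $\lambda\leq\sum_em_e=\sum_xn_x$, so
\[
\E_{\T_L}\Bigl[\prod_e\sqrt{m_e!}\Bigr]\leq
\Bigl(\sum_{m\geq0}\frac{(CJ\max(1,\alpha))^m}{\sqrt{m!}}\Bigr)^{d|\T_L|}.
\]
Jensen's inequality and symmetry bound $\E_{\T_L}[\log m_e!]$ uniformly.
\end{proof}

\section{Poisson-Dirichlet correlations}
\label{sec PD}

\subsection{The Ewens law}

The distribution $\PD(\theta)$ is the law of the decreasing rearrangement of
$(\beta_j\prod_{i<j}(1-\beta_i))_{j\geq1}$, where the $\beta_j$ are
independent Beta$(1,\theta)$ variables.

A nonnegative sequence $p$ with $\sum_Bp_B\leq1$ defines a random set
partition, its \emph{paintbox}. Each index independently chooses $B$ with
probability $p_B$, or stays alone with the remaining probability, and indices
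with the same choice form a block. When $p$ has law $\PD(\theta)$, a
partition $X$ of $\{1,\dots,k\}$ has probability
\begin{equation}
M_\theta(X)=\frac{\prod_{I\in X}\theta\,(|I|-1)!}
{\theta(\theta+1)\cdots(\theta+k-1)}.
\end{equation}
Conversely, if the paintbox of a random $p$ has law $M_\theta$ for all $k$,
then $p^\downarrow$ has law $\PD(\theta)$. This is Kingman's correspondence;
see \cite[Chapters 2 and 3]{Pit}.

\begin{lemma}
\label{lem Ewens}
Let $\Pi$ be a permutation-invariant probability on the partitions of
$\{1,\dots,k\}$. If $\sum_{X'\prec X}\Pi(X')=\theta\,\Pi(X)$ whenever 1 and 2
share a block of $X$, then $\Pi=M_\theta$.
\end{lemma}

\begin{proof}
The law $M_\theta$ satisfies these equations because
$\sum_{j=0}^n\binom nj j!(n-j)!=(n+1)!$. By permutation invariance, they
express the probability of any partition with a nontrivial block through
partitions with more blocks. Thus they determine $\Pi$ up to the factor
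$\Pi(\{1\},\dots,\{k\})$, which normalisation fixes.
\end{proof}

\subsection{The conjecture and the known case}

For sites $\boldsymbol x=(x_1,\dots,x_k)$ and $\boldsymbol q\in\N^k$, let
$E_X(\boldsymbol x,\boldsymbol q)$ be the event that the pairs $(x_j,q_j)$
exist and that the loops partition them according to $X$. A sequence
$\boldsymbol x^{(n)}$ is \emph{splashing} if the distances between its $k$
sites all tend to infinity. The conjecture of \cite[Section 4.4]{BU} is that,
for $X$ without singletons, the probability of
$E_X(\boldsymbol x^{(n)},\boldsymbol q)$ tends to $M_{\alpha/2}(X)$ times a
product of one-point probabilities of lying on a long loop.

Consider the XY wire model. Call $J$ \emph{generic} if the pressure
$\lim_L|\Lambda_L|^{-1}\log Z_{\Lambda_L}$ is differentiable at $J$; this
excludes at most countably many values. Theorems 5.1 and 5.2 of \cite{BU}
provide a constant $\tilde m(d,J)\geq0$, positive for $J$ above a finite
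threshold $J_{\rm c}(d)$, such that for generic $J$ and even $k$,
\begin{equation}
\label{BU}
\lim_{n\to\infty}\lim_{L\to\infty}\sum_{X\text{ even}}\sum_{\boldsymbol q}
\E_{\Lambda_L}\biggl[\frac{1_{E_X(\boldsymbol x^{(n)},\boldsymbol q)}}
{\prod_j(n_{x_j^{(n)}}+1)}\biggr]
=\tilde m(d,J)^k\sum_{X\text{ even}}M_1(X).
\end{equation}
Here a partition is even if all its blocks have even size.

\section{Main results --- Loop correlations and loop lengths}
\label{sec results}

Our first theorem gives each term of \eqref{BU} separately, as well as the
partitions that are not even. It needs neither generic $J$ nor the particular
weights $1/(n_x+1)$.

\begin{theorem}
\label{thm XY}
Consider the XY wire model with any $J>0$. Under $\P_{\Lambda_L}$, the pair
$(w,\sim)$ converges to a limit state $\P$. For every partition $X$ of
$\{1,\dots,k\}$ without singletons, every splashing sequence, every
$\boldsymbol q\in\N^k$, and every bounded $f:\N_0\to\R$,
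\[
\lim_{n\to\infty}\lim_{L\to\infty}\E_{\Lambda_L}
\Bigl[1_{E_X(\boldsymbol x^{(n)},\boldsymbol q)}
\prod_{j=1}^kf(n_{x_j^{(n)}})\Bigr]
=M_1(X)\prod_{j=1}^k\E\bigl[f(n_0)1_{(0,q_j)\text{\rm\ on a strand}}\bigr].
\]
If we sum over $\boldsymbol q$ before taking limits, the result is
$M_1(X)\,\E[f(n_0)\tilde n_0]^k$. The constant $\E[\tilde n_0/(n_0+1)]$ is
positive for all $J>J_{\rm c}(d)$, and it equals $\tilde m(d,J)$ for generic
$J$.
\end{theorem}

For example, $k$ distant pairs on strands all belong to one loop with
limiting probability $1/k$.

We turn to the lengths $\ell_1\geq\ell_2\geq\dots$ of the loops on the torus.
Fix any cutoff with $\tilde\ell_L\to\infty$ and $\tilde\ell_L/|\T_L|\to0$,
and put
\[
\fm_L=\frac1{|\T_L|}\sum_j\ell_j1_{\ell_j\geq\tilde\ell_L},\qquad
I_d=\int_{[-\pi,\pi]^d}\frac{\dd k}{(2\pi)^d\,\varepsilon(k)},
\]
where $\varepsilon(k)=2\sum_i(1-\cos k_i)$. Note that $I_d<\infty$ and that
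$\fm_L$ is tight.

\begin{theorem}
\label{thm lengths}
Consider the $O(N)$ wire model on $\T_L$, with integer $N\geq2$ and $J>0$.
\begin{itemize}
\item[(a)] Every subsequential limit in law of
$(\fm_L,\ell_1/|\T_L|,\ell_2/|\T_L|,\dots)$ has the form
$(\fm,\fm Z_1,\fm Z_2,\dots)$, where $(Z_j)$ has law $\PD(\frac N2)$ and is
independent of $\fm$.
\item[(b)] If $J>2NI_d$, then $\fm>0$ almost surely. Consequently, along the
full sequence,
\[
\Bigl(\frac{\ell_1}{\fm_L|\T_L|},\frac{\ell_2}{\fm_L|\T_L|},\dots\Bigr)
\longrightarrow\PD(\tfrac N2)\quad\text{in law}.
\]
\item[(c)] If $N=2$ and $J>J_{\rm c}(d)$ is generic, then
$\fm_L\to\E[\tilde n_0]>0$ and $|\T_L|^{-1}\sum_j\ell_j\to\E[n_0]$ in
probability, with $\E$ as in Theorem~\ref{thm XY}.
\end{itemize}
\end{theorem}

Since $\sum_jZ_j=1$, part (a) also says that loops of intermediate length
carry no mass. Parts (a) and (c) give the conjecture on lengths of
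\cite[Section 4.1]{BU} for the periodic XY wire model at generic
$J>J_{\rm c}(d)$.

Both theorems rest on the following one. Let $\Omega_\infty$ be the event
that $w$ has infinitely many strands. The \emph{density} of a set of pairs is
the limit of $|\Lambda_R|^{-1}$ times the number of its pairs in $\Lambda_R$.

\begin{theorem}
\label{thm general}
Let $\P$ be a regular limit state, with any $\alpha$, $J$, $U$ as in
Section~\ref{sec setting}. Almost surely on $\Omega_\infty$, conditionally on
$w$,
\begin{itemize}
\item[(a)] the partition induced by $\sim$ on any $k$ distinct strands has
law $M_{\alpha/2}$;
\item[(b)] each class $B$ has a density $\rho p_B$, where $\rho>0$ is the
density of the union of all strands, and $p^\downarrow$ has law
$\PD(\frac\alpha2)$.
\end{itemize}
Furthermore,
\begin{itemize}
\item[(c)] $\P(\Omega_\infty,\text{ some strand visits both $0$ and $x$})\to0$
as $|x|\to\infty$.
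\end{itemize}
\end{theorem}

\section{The partition of the strands}
\label{sec strands}

Fix a regular limit state. In Sections~\ref{sec dens}--\ref{sec indist} we
use only regularity and Proposition~\ref{prop basic}(a),(b). These also hold
when $\sim$ is replaced by the relation ``on the same wire'', so the
conclusions hold for that relation too. We use the standard fact that, for a
stationary field, every translation-invariant event agrees almost surely with
a tail event \cite[Proposition 14.9]{Geo}.

\subsection{Densities}
\label{sec dens}

For a link or pair $a$, let $v_a\in\ell^2(\text{classes})$ be the indicator
vector of its class. For bounded $f\geq0$, set
\[
V^f_R=\frac1{|\Lambda_R|}\sum_{x\in\Lambda_R}f(n_x)\sum_{q=1}^{n_x}v_{(x,q)},
\qquad
\rho^f_R=\frac1{|\Lambda_R|}\sum_{x\in\Lambda_R}f(n_x)\tilde n_x.
\]
We omit $f$ when $f=1$. By the ergodic theorem $\rho^f_R$ has a limit
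$\rho^f$, and $\rho>0$ almost surely on the event that strands exist.

\begin{lemma}
\label{lem dens}
Almost surely $V^f_R$ converges in $\ell^2$ to a vector $V^f$.
\end{lemma}

\begin{proof}
The sum $\sum_Bc_BV^f_R(B)$ is an ergodic average of $(w,c)$, so it converges
almost surely. Given $(w,\sim)$ it is bounded uniformly in $R$ and in the
signs, so it converges in $L^2$ with respect to the signs. The map
$V\mapsto\sum_Bc_BV(B)$ is an isometry from $\ell^2$ into this $L^2$ space.
\end{proof}

In particular every class and every wire has a density. For the rest of this
section we assume $\P(\Omega_\infty)>0$ and condition on $\Omega_\infty$.
This event is translation invariant and is determined by $w_{D^c}$ for every
$D$, so regularity and Proposition~\ref{prop basic}(a)--(c) are preserved.
Define
\begin{equation}
p=V/\rho,\qquad S=\sum_Bc_Bp_B.
\end{equation}
The vector $p$ vanishes on finite loops and $\sum_Bp_B\leq1$. The variable
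$S$ is a translation-invariant function of $(w,c)$, since $\rho S$ is the
spatial average of $\sum_qc_{(x,q)}$.

\subsection{Hidden strands and entropy}

Fix $\delta\in(0,1)$. Mark each strand as {\bf hidden} with probability
$\delta$, independently of everything else. All other wires are
{\bf visible}. We use three stationary fields:
\begin{itemize}
\item $\omega_x$ consists of $w_x$ and the marks of the links at $x$;
\item $Y_x$ consists of $\omega_x$ and the signs of these links;
\item $\xi_x$ is the set of visible pairs of labelled links at $x$.
\end{itemize}
For a box $D$, let $\beta_D$ consist of $\sigma_D$ and the marks and signs of
the boundary links. Put
\[
\cF_D=\sigma(Y_{D^c},\sigma_D,\xi)=\sigma(Y_{D^c},\beta_D,\xi_D),
\qquad \cT=\bigcap_D\cF_D.
\]
The $\sigma$-fields $\cF_D$ decrease as $D$ grows, so $\cT$ is preserved by
translations. It contains $\sigma(\xi)$ and, up to null sets, all
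translation-invariant events of $Y$.

The marks and signs of outer links are generated from
$(\sigma_D,w_{D^c},\sim_D)$ by independent randomness. The variable $Y_D$ is
a function of $w_D$, $\beta_D$, and independent signs for the loops inside
$D$. Thus Proposition~\ref{prop basic}(b) makes $Y_D$ independent of
$(Y_{D^c},\sim_D)$ given $\beta_D$. As $\xi_D$ is a function of $Y_D$,
\begin{equation}
\label{Markov}
Y_D\text{ and }(Y_{D^c},\sim_D)\text{ are independent given }(\beta_D,\xi_D).
\end{equation}

\begin{lemma}
\label{lem entropy}
For every box $D$, $\omega_D$ is independent of $\cT$ given
$(\omega_{D^c},\xi)$.
\end{lemma}

\begin{proof}
Link numbers have finite mean, hence finite entropy. There are at most
$(4n)^n$ ways to match, mark, and sign $n$ given links. Using
$\E[m_e\log m_e]<\infty$ and the convexity of $t\log t$, we get
\begin{equation}
\label{surface}
H(Y_0)<\infty,\qquad H(\beta_{\Lambda_R})=O(R^{d-1}\log R).
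\end{equation}

Let $T$ be $\cT$-measurable with finitely many values, and let $T_x$ be its
translate by $x$. Each $T_x$ is $\cF_{\Lambda_R}$-measurable. By
\eqref{Markov} and stationarity, for $x\in\Lambda_{R-K}$,
\[
H(T_x\,|\,\beta_{\Lambda_R},\xi_{\Lambda_R})=H(T_x\,|\,Y_{\Lambda_R})
\leq H(T\,|\,Y_{\Lambda_K}).
\]
The right side tends to 0 as $K\to\infty$, because $T$ is a function of $Y$.
Summing over $x$ and using \eqref{surface}, we obtain
\begin{equation}
\label{zero entropy}
H\bigl((T_x)_{x\in\Lambda_R}\,\big|\,\xi\bigr)=o(R^d).
\end{equation}

Now fix $K$ with $D\subset\Lambda_K$. Place disjoint boxes $z_i+\Lambda_K$,
$i=1,\dots,n$, inside $\Lambda_R$, with $n$ of order $R^d$. Let $D_i=z_i+D$,
and let $O$ be the complement of $\bigcup_iD_i$ in $\Z^d$. The chain rule and
stationarity give
\begin{align*}
nH(\omega_D\,|\,\omega_{D^c},\xi)
&\leq H(\omega_{D_1},\dots,\omega_{D_n}\,|\,\omega_O,\xi)\\
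&\leq H(T_{z_1},\dots,T_{z_n}\,|\,\xi)
+nH(\omega_D\,|\,\omega_{\Lambda_K\setminus D},\xi,T).
\end{align*}
Divide by $n$, let $R\to\infty$ using \eqref{zero entropy}, and then let
$K\to\infty$. This yields
$H(\omega_D|\omega_{D^c},\xi)\leq H(\omega_D|\omega_{D^c},\xi,T)$. The
entropies are finite, so $\omega_D$ and $T$ are conditionally independent.
\end{proof}

\subsection{Grafting and indistinguishability}
\label{sec indist}

Choose countably many events that generate $\cT$ up to null sets. Let $\zeta$
be the family of indicators of all their translates. It is a stationary field
that generates $\cT$ up to null sets.

Let $\Gamma,\Gamma'$ be two distinct strands, each with a chosen direction.
Choose a pair of $\Gamma$ at a site $x$, a pair of $\Gamma'$ at $x'\neq x$,
and a self-avoiding lattice path from $x$ to $x'$. On each edge $e$ of this
path add two links, with labels $m_e+1$ and $m_e+2$. Pair the new links at
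the intermediate sites so that they form two tracks. Cut the two chosen
pairs. Use one track to join the past of $\Gamma$ to the future of $\Gamma'$,
and the other to join the two remaining halves. We call this operation a
{\bf graft}. It replaces two strands by two strands that meet at $x$, and it
leaves all other wires unchanged. It replaces a pattern in some box $D$ by a
compatible one, so there are countably many grafts to consider.

Let $\Phi$ be one of them. We apply it to $\omega$ when the two strands are
hidden, and we declare the two new strands hidden. By
Proposition~\ref{prop basic}(a) and the independence of the marks,
$\E[\psi(\Phi\omega);\Phi\text{ applies}]\leq C\,\E[\psi(\omega)]$ for all
$\psi\geq0$. By Lemma~\ref{lem entropy}, the conditional law of $\zeta$ given
$\omega$ is a function of $(\omega_{D^c},\xi)$, which $\Phi$ does not change.
Integrating against this conditional law, we get, for all $\psi\geq0$,
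\begin{equation}
\label{graft}
\E[\psi(\Phi\omega,\zeta);\ \Phi\text{ applies}]\leq C\,\E[\psi(\omega,\zeta)].
\end{equation}

A directed link $a$ on a strand determines the sequence
$\Gamma_a=(a_j)_{j\in\Z}$ of its directed links, with $a_0=a$. Define a
finite measure on the couples $(Y,a)$ by
\[
\nu[\psi]=\E\sum_a\psi(Y,a),
\]
where the sum is over hidden directed links starting at 0. Let $\Theta$
replace $a_0$ by $a_1$ and translate the starting point of $a_1$ to the
origin. The successor map is a bijection of the hidden directed links, so
translation invariance implies that $\Theta$ is invertible and preserves
$\nu$. It also acts on the couples $(\zeta,\Gamma_a)$.

The next lemma is a version of the grafting argument of \cite{EPT}, with
$\zeta$ as environment.

\begin{lemma}
\label{lem indist}
Let $h(\zeta,\Gamma_a)$ be bounded, with $h\circ\Theta=h$ $\nu$-almost
everywhere. Then $h=\bar h(Y)$ $\nu$-almost everywhere, for some
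translation-invariant $\bar h$.
\end{lemma}

\begin{proof}
Choose uniformly bounded functions $h_i$, each depending on $\zeta$ and on
finitely many $a_j$, with $\sum_i\nu[|h-h_i|]<\infty$. Put
\[
h_\pm=\limsup_{i\to\infty}\,\limsup_{n\to\infty}\frac1n\sum_{j=1}^n
h_i\circ\Theta^{\pm j}.
\]
By Birkhoff's theorem the inner limit is the conditional expectation of $h_i$
given the $\Theta$-invariant sets. It is within $\nu[|h-h_i|]$ of $h$ in
$L^1$, so $h_+=h_-=h$ almost everywhere.

Extend $h_\pm$ by translation to paths rooted anywhere. They do not depend on
the root. For fixed $\zeta$, the function $h_+$ takes equal values on two
directed paths whose futures eventually coincide, and likewise for $h_-$ and
pasts. By stationarity, almost surely $h_+=h_-$ on every directed hidden
strand. By \eqref{graft}, almost surely the same holds after any graft of
hidden strands, with the same $\zeta$. Looking at the strand with the past of
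$\Gamma$ and the future of $\Gamma'$, we find
$h_-(\zeta,\Gamma)=h_+(\zeta,\Gamma')$ for all distinct hidden strands and
all directions. There are infinitely many hidden strands, so all these values
coincide. Their common value is $\bar h$.
\end{proof}

Apply the lemma to the density of $\Gamma_a$, truncated at 1. Infinitely many
hidden strands share this value and their total density is finite, so the
value is zero. As marks are independent, every strand has density zero. Let
$t_R(\gamma)$ be $|\Lambda_R|^{-1}$ times the number of pairs of the wire
$\gamma$ in $\Lambda_R$. Lemma~\ref{lem dens} for the relation ``on the same
wire'' now gives
\begin{equation}
\label{thin}
\sum_\gamma t_R(\gamma)^2\longrightarrow0\quad\text{almost surely}.
\end{equation}

\begin{proposition}
\label{prop sign}
Fix a link $a$, with a direction. Let $F$ be zero unless $a$ is present and
hidden, in which case it is a bounded function of $(\xi,\Gamma_a)$. Then
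\[
\E[F\,(c_a-S)\,|\,\cF_{\Lambda_R}]\longrightarrow0\quad\text{in }L^2
\text{ as }R\to\infty.
\]
\end{proposition}

\begin{proof}
Let $h$ be the conditional expectation under $\nu$ of $c_{a_0}$ given
$(\zeta,\Gamma_{a_0})$. Signs are constant along strands, so $h$ is
$\Theta$-invariant, and $h=\bar h$ by Lemma~\ref{lem indist}.

By \eqref{thin} and a second moment computation, hidden pairs have density
$\delta\rho$. In the same way
$\sum_\gamma t_R(\gamma)(1_{\gamma\text{ hidden}}-\delta)c_\gamma$ tends to 0
in probability; here we use the independent marks for strands and the
independent signs for finite loops. So the sum of the signs of the hidden
pairs at a site has spatial average $\delta\rho S$. Any bounded
translation-invariant $g(Y)$ is almost surely a function of $\zeta$. The
ergodic theorem then gives
\[
2\delta\,\E[g\rho S]=\nu[g\,c_{a_0}]=\nu[g\bar h]=2\delta\,\E[g\rho\bar h].
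\]
Hence $\bar h=S$.

We may assume that $a$ starts at 0. Testing the identity $h=S$ against
$1_{a_0=a}F$ times a function of $\zeta$ gives $\E[F(c_a-S)|\cT]=0$. The
claim follows by reverse martingale convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm general}}

\emph{Step 1: from signs to classes.} Take $a$ and $F$ as in
Proposition~\ref{prop sign}, and let
$\cH_D=\sigma(\omega_{D^c},\sigma_D,\xi,\sim_D)$. Name each class that has an
outer link by its first outer link in a fixed enumeration. This covers all
classes of strands. The vector $p$ is then $\cH_D$-measurable. So is $v_b$ on
the event that $b$ lies on a visible strand, since $\xi$ lets us follow that
strand out of $D$. Set
\[
z_D=\E[F\,(v_a-p)\,|\,\cH_D].
\]
Given $(\omega,\sim)$, the signs of the named classes are independent and
uniform. Together with $\cH_D$ they generate $\cF_D\vee\sigma(\sim_D)$.
Therefore, by \eqref{Markov},
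\[
\sum_Bc_Bz_D(B)=\E[F(c_a-S)\,|\,\cF_D,\sim_D]=\E[F(c_a-S)\,|\,\cF_D].
\]
The left side has second moment $\E\|z_D\|^2$, which thus tends to 0 along
$D=\Lambda_R$. It follows that
\begin{equation}
\label{replace}
\E[F\,(u,v_a-p)]=0
\end{equation}
for every random vector $u$ with $\|u\|\leq1$ that is $\cH_D$-measurable for
all $D$. Indeed, the left side equals $\E(u,z_D)$ for each $D$.

\smallskip
\emph{Step 2: the partition is a paintbox.} Fix links $a_1,\dots,a_k$ inside
a box $\Lambda_r$, and a pattern $\eta$ in that box. Let $E$ be the event
that $w_{\Lambda_r}=\eta$ and that the $a_j$ lie on distinct strands. For a
partition $X$, put
\[
\Psi_X(v_1,\dots,v_k)=\prod_{I\in X,\,|I|\geq2}\ \sum_B\prod_{j\in I}v_j(B).
\]
We claim that
\begin{equation}
\label{paintbox}
\E[1_E\Psi_X(v_{a_1},\dots,v_{a_k})]=\E[1_E\Psi_X(p,\dots,p)].
\end{equation}
We replace the arguments by $p$ one at a time. Replacing the $i$th argument
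changes $\Psi_X$ by $(u,v_{a_i}-p)$, where $\|u\|\leq1$ and $u$ is a function
of $p$ and of the $v_{a_j}$, $j\neq i$. Let $F$ be the indicator of the
following three conditions:
\begin{itemize}
\item $a_i$ is hidden;
\item the other $a_j$ lie on distinct visible strands;
\item in $\Lambda_r$, the visible pairs and the pairs of $\Gamma_{a_i}$
together form $\eta$.
\end{itemize}
Setting $u=0$ when the second condition fails, we can apply \eqref{replace}.
If $\Gamma_{a_i}$ is the only hidden strand that visits $\Lambda_r$, then
$F=1_E$. Hence $\delta^{-1}\E[F|w,\sim]$ is at most 1 and tends to $1_E$ as
$\delta\to0$. We get $\E[1_E(u,v_{a_i}-p)]=0$, which proves \eqref{paintbox}.

On the left of \eqref{paintbox}, $\Psi_X$ indicates that the induced
partition is at least as coarse as $X$. On the right it is the probability of
that event for the paintbox of $p$. By M\"obius inversion, and since $r$ and
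$\eta$ are arbitrary, the partition of any $k$ distinct strands has
conditional law $\Pi_w$ given $w$, where $\Pi_w$ is the paintbox law averaged
over $p$ given $w$. In particular $\Pi_w$ is permutation invariant and does
not depend on the choice of strands.

\smallskip
\emph{Step 3: splitting and merging.} For $X$ with 1 and 2 in one block, let
\[
R_X(w)=\sum_{X'\prec X}\Pi_w(X')-\theta\,\Pi_w(X).
\]
For a set $\boldsymbol b$ of four links at a site $x$, let $C_{\boldsymbol b}$
be the event that they form two pairs at $x$ lying on distinct strands. It is
invariant under re-pairing $\boldsymbol b$, because the four half-strands are
disjoint and infinite. On this event choose $a_3,\dots,a_k$ on $k-2$ further
strands, taking the first available links in a fixed enumeration. This choice
is also invariant. Proposition~\ref{prop basic}(c), summed over the possible
choices, gives $\E[1_A1_{C_{\boldsymbol b}}R_X]=0$ for all
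$A\in\sigma(w_z:z\neq x)$.

Fix a local event $A$ and average over the translates of $\boldsymbol b$. We
obtain $\E[1_A\kappa_{\boldsymbol b}R_X]=0$, where $\kappa_{\boldsymbol b}$
is the spatial frequency of $C_{\boldsymbol b}$. So $R_X=0$ almost surely
outside the invariant event $\Omega_0$ where all $\kappa_{\boldsymbol b}$
vanish. On $\Omega_0$, almost surely no two strands visit a common site. Up
to a null set, $\Omega_0$ is a tail event of $w$. If it had positive
probability, some graft would apply on a part of it of positive probability.
By Proposition~\ref{prop basic}(a), two strands would then meet with positive
probability on $\Omega_0$. Thus $\P(\Omega_0)=0$. Lemma~\ref{lem Ewens} gives
$\Pi_w=M_\theta$, which is (a), and Kingman's correspondence gives (b).

\smallskip
\emph{Step 4: proof of} (c). Apply Proposition~\ref{prop sign} to the
relation ``on the same wire'', for which $S=0$, with
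$F=1_{a\text{ hidden}}$. Give absent links the sign 0. For a link $b$ outside
$\Lambda_R$,
\[
\delta\,\P(a,b\text{ lie on one strand})=\E[Fc_ac_b]
\leq\E\bigl|\E[Fc_a\,|\,\cF_{\Lambda_R}]\bigr|,
\]
and the right side tends to 0. Tightness of the link numbers gives (c).
\qed

\medskip
We record one consequence. For bounded $f\geq0$,
\begin{equation}
\label{weights}
V^f=\rho^fp\quad\text{almost surely on }\Omega_\infty.
\end{equation}
Indeed, the contribution of the strands to $\rho_RV^f_R-\rho^f_RV_R$ has the
form $\sum_\gamma s_\gamma v_\gamma$. The coefficients are functions of $w$
with $\sum s_\gamma=0$, and $\sum s_\gamma^2\to0$ by \eqref{thin}. By (a),
the conditional mean of its squared norm is
$\frac\theta{1+\theta}\sum s_\gamma^2$. Fatou's lemma gives \eqref{weights}.

\section{Random wires and $O(N)$ spin systems}
\label{sec spins}

We now consider the $O(N)$ wire model, $N\geq2$. The associated spins
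$\varphi_x\in\mathbb S^{N-1}$ have density proportional to
$\exp(2J\sum_{\{x,y\}}\varphi_x\cdot\varphi_y)$, with the sum over edges.

\subsection{A four-point identity}

The following formula is a small extension of \cite[Proposition 6.1]{BU}.

\begin{lemma}
\label{lem trace}
On a finite graph, for distinct sites $x_j$ and symmetric traceless matrices
$\sA_j$,
\[
\Bigl\langle\prod_j\varphi_{x_j}\cdot\sA_j\varphi_{x_j}\Bigr\rangle
=\E\Bigl[\prod_j\frac1{n_{x_j}+\frac N2}\sum_{\boldsymbol q}
\prod_{\text{\rm loops }\gamma}\frac1N\tr
\prod_{j:(x_j,q_j)\in\gamma}\sA_j\Bigr].
\]
The sum is over $q_j\leq n_{x_j}$, and matrices are multiplied in their order
along $\gamma$.
\end{lemma}

\begin{proof}
Expand the exponentials, so that a link on $\{x,y\}$ carries
$2J\sum_i\varphi_x^{(i)}\varphi_y^{(i)}$. The spherical average of a product
of $2n$ coordinates is $2^{-n}\e^{-U(n)}$ times the number of pairings of the
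factors that match equal indices. Summing over indices gives a factor $N$ for
each loop, and hence the wire weights. At $x_j$ there are two more factors.
Pairing them together gives $\tr\sA_j=0$. Otherwise they are inserted in one
of the $n_{x_j}$ pairs, in one of two equivalent ways. The spherical constant
at $x_j$ is divided by $2n_{x_j}+N$.
\end{proof}

Let $\sA$ and $\sB$ be the symmetric matrices of the forms
$(\varphi^{(1)})^2-(\varphi^{(2)})^2$ and $2\varphi^{(1)}\varphi^{(2)}$. Let
$\sfa_D,\sfb_D$ be the averages of these forms over a set $D$ of sites, and
define
\[
\Delta(D,D')=\tfrac12\bigl\langle(\sfa_D\sfb_{D'}-\sfb_D\sfa_{D'})^2\bigr\rangle.
\]
View each loop $\gamma$ as an oriented circle on which its pairs occupy
consecutive arcs. For each pair at a site $x\in D$, spread the mass
$|D|^{-1}(n_x+\frac N2)^{-1}$ uniformly on its arc. Write the resulting
measure as $W_\gamma\mu_\gamma$, with $\mu_\gamma$ a probability measure.
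Then $\sum_\gamma W_\gamma\leq1$. Define $W'_\gamma,\mu'_\gamma$ from $D'$ in
the same way, and put
\[
\Xi_\gamma=6\iint\bigl(\mu'_\gamma[s,t]-\mu_\gamma[s,t]\bigr)^2
\mu_\gamma(\dd s)\mu_\gamma(\dd t),
\]
where $[s,t]$ is the arc from $s$ to $t$. We set $\Xi_\gamma=0$ if
$W_\gamma W'_\gamma=0$.

\begin{proposition}
\label{prop four}
Uniformly in the graph, up to an error $O(1/|D|+1/|D'|)$,
\[
\Delta(D,D')=\frac4{N^2}\E\bigl[\|W\|^2\|W'\|^2-(W,W')^2\bigr]
+\frac2N\E\sum_\gamma(W_\gamma W'_\gamma)^2\,\Xi_\gamma.
\]
\end{proposition}

Both terms are nonnegative. Thus a small $\Delta$ forces $D$ and $D'$ to see
the loops in the same proportions, and to be evenly interlaced along each
loop.

\begin{proof}
Terms with coinciding sites account for the error. For the others we use
Lemma~\ref{lem trace} with
\[
\tr\sA^2=\tr\sB^2=\tr\sA^2\sB^2=2,\qquad\tr\sA\sB\sA\sB=-2,\qquad\tr\sA\sB=0.
\]
Let $P_\gamma$ be the probability that two samples of $\mu_\gamma$ and two
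samples of $\mu'_\gamma$, all independent, alternate around the circle. Up to
the error, $\langle\sfa_D^2\sfb_{D'}^2\rangle$ and
$\langle\sfb_D^2\sfa_{D'}^2\rangle$ both equal
\[
\E\Bigl[\frac4{N^2}\sum_{\gamma\neq\gamma'}(W_\gamma W'_{\gamma'})^2
+\frac2N\sum_\gamma(W_\gamma W'_\gamma)^2(1-2P_\gamma)\Bigr].
\]
In $\langle\sfa_D\sfb_D\sfa_{D'}\sfb_{D'}\rangle$, four matrices on one loop
alternate with probability $\frac12(1-P_\gamma)$. This correlation therefore
equals
\[
\E\Bigl[\frac4{N^2}\sum_{\gamma\neq\gamma'}
W_\gamma W'_\gamma W_{\gamma'}W'_{\gamma'}
+\frac2N\sum_\gamma(W_\gamma W'_\gamma)^2P_\gamma\Bigr].
\]
It remains to see that $1-3P_\gamma=\Xi_\gamma$, a circular version of a
two-sample identity of Lehmann \cite{Leh}. Sample $s,t$ from $\mu_\gamma$,
and put $u=\mu_\gamma[s,t]$ and $z=\mu'_\gamma[s,t]-u$. The variable $u$ is
uniform on $[0,1]$ given $s$, and also given $t$. Moreover $z=G(t)-G(s)$ for
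a function $G$ on the circle. So $(1-2u)z$ has mean zero, and
\[
P_\gamma=\mathrm E[2(u+z)(1-u-z)]=\tfrac13-2\,\mathrm E[z^2].\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem many}
Consider a regular limit state of the $O(N)$ wire model with $g_L=1$. Assume
that the spin measures converge, along the same subsequence, to a
translation-invariant limit. Then almost surely there are either no strands
or infinitely many.
\end{lemma}

\begin{proof}
Take $D=\Lambda_r$ and $D'=\Lambda_R$, and let $L$, then $R$, then $r$ tend
to infinity. By the ergodic theorem for the spins, $\Delta(D,D')\to0$.

Couple the wire configurations so that they converge locally almost surely.
If there are finitely many strands and at least one, then some strand
$\Gamma$ has positive density. Since $\E[n_0]<\infty$, its density $\tau$
with weights $(n_x+\frac N2)^{-1}$ is also positive. Let $\Sigma$ be the
finite piece of $\Gamma$ between its first and last visits to $\Lambda_r$.
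For large $L$ it is an arc of a loop $\gamma$. In our order of limits,
$W_\gamma$, $W'_\gamma$, and $\mu_\gamma(\Sigma)$ are all at least
$\tau-o(1)$, while $\mu'_\gamma(\Sigma)\to0$. Restricting the integral to
arcs $[s,t]\subset\Sigma$ gives $\Xi_\gamma\geq\tau^4/2-o(1)$. By
Proposition~\ref{prop four} and Fatou's lemma, this has probability zero.
\end{proof}

\subsection{Alignment on the torus}

We use Gaussian domination \cite{FSS}. For $h:\T_L\to\R^N$ with zero sum, and
with the unitary Fourier transform,
\begin{equation}
\label{GD}
\langle\e^{(h,\varphi)}\rangle\leq
\exp\sum_{k\neq0}\frac{|\hat h(k)|^2}{4J\varepsilon(k)},
\qquad
\langle|\hat\varphi(k)|^2\rangle\leq\frac N{2J\varepsilon(k)}\quad(k\neq0).
\end{equation}

\begin{lemma}
\label{lem align}
We have $\displaystyle\lim_{r\to\infty}\limsup_{L\to\infty}
\frac1{|\T_L|}\sum_{y\in\T_L}\Delta(\Lambda_r,y+\Lambda_r)=0$ along a
subsequence of any given sequence of tori.
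\end{lemma}

\begin{proof}
Consider first any local limit of the torus spin measures. It is a Gibbs
state, invariant under translations and under $O(N)$. Let $\bar\varphi$ and
$Q$ be the spatial averages of $\varphi_x$ and of
$\varphi_x\varphi_x^{\mathsf T}-\frac1N\mathrm{Id}$. We claim that almost
surely
\begin{equation}
\label{axial}
Q\text{ is a multiple of }
\bar\varphi\bar\varphi^{\mathsf T}-\tfrac1N|\bar\varphi|^2\,\mathrm{Id}.
\end{equation}

We use the embedded Ising model of Wolff \cite{Wol} and the Edwards--Sokal
coupling \cite{ES}. On the torus, open each edge $e=\{x,y\}$ with
$\varphi_x^{(1)}\varphi_y^{(1)}>0$ independently, with probability
$r_e=1-\exp(-4J|\varphi_x^{(1)}\varphi_y^{(1)}|)$. Condition on
$|\varphi^{(1)}|$ and on the other components. Then, given the other edges,
$e$ is open with probability in $[r_e/2,r_e]$; and given all edges, the signs
of $\varphi^{(1)}$ on the clusters are independent and uniform. Take a joint
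local limit of spins and edges. In it $r_e\in(0,1)$ almost surely, so the
edge process is stationary with finite energy. By the theorem of Burton and
Keane \cite{BK} it has at most one infinite cluster. Finite clusters still
have independent signs, so they do not contribute to the spatial averages of
$\varphi^{(1)}$ and $\varphi^{(1)}\varphi^{(2)}$. On the infinite cluster
$\varphi^{(1)}$ has constant sign. Hence $|Q_{12}|\leq|\bar\varphi^{(1)}|$.

By $O(N)$ invariance and continuity, almost surely
$|u\cdot Qu'|\leq|u\cdot\bar\varphi|$ for all orthonormal $u,u'$. So every
unit vector orthogonal to $\bar\varphi$ is an eigenvector of $Q$. As $Q$ is
symmetric and traceless, this proves \eqref{axial}, including when
$\bar\varphi=0$.

Now let $y$ be uniform on $\T_L$, and take a joint local limit of the spins
around 0 and around $y$. Let $\chi_r(k)$ be the average of
$\e^{\mathrm ik\cdot x}$ over $\Lambda_r$. By \eqref{GD}, the mean square
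distance between the averages of $\varphi$ over a translate of $\Lambda_r$
and over $\T_L$ is asymptotically at most
\[
\frac N{2J}\int_{[-\pi,\pi]^d}\frac{|\chi_r(k)|^2}{\varepsilon(k)}
\frac{\dd k}{(2\pi)^d}.
\]
This tends to 0 as $r\to\infty$, since $d\geq3$. The two windows therefore
have the same $\bar\varphi$. By \eqref{axial} their matrices satisfy
$\tr(\sA Q)\tr(\sB Q')=\tr(\sB Q)\tr(\sA Q')$. Bounded convergence completes
the proof.
\end{proof}

\section{Loop correlations and lengths in the spin wire models}
\label{sec proofs}

\subsection{The XY model with free boundary conditions}

Write $\varphi_x=(\cos\phi_x,\sin\phi_x)$. Ginibre's inequality \cite{Gin}
implies that $\langle\cos\sum_xk_x\phi_x\rangle$, with integers $k_x$, is
nondecreasing in each nonnegative edge coupling. The corresponding sines have
mean zero. Hence the spin measures on $\Lambda_L$ converge to a
translation-invariant state, denoted $\langle\cdot\rangle$ in this
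subsection.

\begin{lemma}
\label{lem free}
For the XY wire model, the law of $(w,c)$ under $\P_{\Lambda_L}$ converges,
and every limit state is regular. Link numbers have uniformly bounded
exponential moments. The limit law of $w$ is mixing of all orders.
\end{lemma}

\begin{proof}
Split the interaction on each edge as
$2J\varphi_x\cdot\varphi_y=b_e^1+b_e^2$, in one of two ways:
\[
b^i_e=2J\varphi_x^{(i)}\varphi_y^{(i)},\qquad\text{or}\qquad
b^{1,2}_e=J\e^{\pm\mathrm i(\phi_x-\phi_y)}.
\]
Expanding gives links of two types, with numbers $m_e^i$. In the first case
the types are the signs of the loops, by the proof of Lemma~\ref{lem trace}.
In the second case they are the directions of the links when the loops are
oriented at random: the orientations account for $2^{\lambda(w)}$, and the
$n_x!$ matchings of incoming to outgoing links cancel $\e^{-U(n_x)}$. In both
cases, for a finite set $\mathcal E$ of edges of a finite graph $G$,
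\begin{equation}
\label{local}
\P_G(m^i_e=k^i_e\text{ for }e\in\mathcal E,\ i=1,2)
=\Bigl\langle\prod_{e\in\mathcal E,\,i}
\e^{-b_e^i}\frac{(b^i_e)^{k_e^i}}{k_e^i!}\Bigr\rangle_G.
\end{equation}
Given all these numbers, the types are arranged uniformly on each edge, and
then the admissible pairings are uniform at each site, all independently. The
first splitting thus gives convergence and translation invariance of $(w,c)$.
The same expansion gives $\E_G[s^{m_e}]\leq\e^{2J(s-1)}$ for $s\geq1$.

By the second splitting, the probability of given patterns in distant boxes
is $\langle f_1\cdots f_k\rangle$. Here $f_j$ is a continuous function of the
spins in a slightly larger box, and it depends only on the $j$th pattern. It
is rotation invariant. It is also invariant under $\phi\mapsto-\phi$, because
all directions in a pattern can be reversed. By induction and translation
invariance, it suffices to prove that
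\begin{equation}
\label{mixing}
\langle f_1\cdots f_k\rangle-\langle f_1\rangle\langle f_2\cdots f_k\rangle\to0
\end{equation}
when the first box is fixed and all mutual distances diverge.

Suppose first that $f_1=\cos\sum k_x\phi_x$, and that each other $f_j$ has
the form $\exp(-\sum s_{xy}\,\varphi_x\cdot\varphi_y)$, with a sum over the
edges of its box and $s_{xy}\in[0,2J]$. Then
$\langle f_1\cdots f_k\rangle/\langle f_2\cdots f_k\rangle$ is the mean of
$f_1$ with some distant couplings reduced. By Ginibre's inequality it
eventually lies between $\langle f_1\rangle_{\Lambda_r}$ and
$\langle f_1\rangle$, for any $r$. This gives \eqref{mixing} in this case.

The cosines span a dense subspace of the even continuous functions. The
exponentials span a dense subspace of the continuous functions of the edge
variables $\varphi_x\cdot\varphi_y$, by uniqueness of Laplace transforms.
Finally, outside a Lebesgue-null set, the edge variables of a box determine
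its spins up to $O(2)$. Indeed, they determine each angle difference up to
sign, and one can change some but not all signs around a plaquette only if a
proper partial sum of its angle differences lies in $\pi\Z$. So each $f_j$ is
an $L^1$ limit of uniformly bounded continuous functions of the edge
variables. These approximations are uniform in the positions of the boxes,
and \eqref{mixing} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm XY}]
By Lemmas~\ref{lem free} and \ref{lem many}, all limit states have the same
law of $w$, with no strands or infinitely many. Theorem~\ref{thm general}(a)
determines the law of $\sim$ given $w$. So the limit state $\P$ is unique.

Since $X$ has no singletons, on $E_X(\boldsymbol x^{(n)},\boldsymbol q)$ any
finite loop through one of the marked pairs reaches another one. The
probability of this tends to 0. By Theorem~\ref{thm general}(c), so does the
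probability that two marked pairs lie on one strand. When they lie on
distinct strands, $E_X$ has conditional probability $M_1(X)$ given $w$. The
expectation under $\P$ is therefore
\[
M_1(X)\,\E\Bigl[\prod_jf(n_{x_j^{(n)}})
1_{(x_j^{(n)},q_j)\text{ on a strand}}\Bigr]+o(1).
\]
It factorises in the limit by mixing of all orders. The exponential moments
justify the sum over $\boldsymbol q$.

Let $\hat m=\E[\tilde n_0/(n_0+1)]$. Comparison with \eqref{BU} for $k=2$
gives $\hat m=\tilde m(d,J)$ at generic $J$. Lemma~\ref{lem trace} and the
case $k=2$ also give
\[
\tfrac12\hat m^2=\lim_{|x|\to\infty}\langle\sin2\phi_0\sin2\phi_x\rangle
=\tfrac12\lim_{|x|\to\infty}\langle\cos2(\phi_0-\phi_x)\rangle.
\]
Thus $\hat m$ is nondecreasing in $J$. As generic values are dense, it is
positive for all $J>J_{\rm c}(d)$.
\end{proof}

\subsection{Macroscopic loops on the torus}

\begin{proof}[Proof of Theorem \ref{thm lengths}]
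We pass to subsequences freely. By Proposition~\ref{prop basic}, the
variables $n_x$ and their spatial averages are uniformly integrable.

(a) Fix a subsequence with a limit state $\P$. We first use a cutoff
$K_L\leq\tilde\ell_L$ that diverges so slowly that the mean number of pairs
at 0 on loops of length at least $K_L$ tends to $\E[\tilde n_0]$. Then lying
on such a loop converges, jointly with the configuration, to lying on a
strand. Let $\fm^*_L$ be $\fm_L$ with this cutoff.

For $z\in\T_L$, let $V_r(z)\in\ell^2(\text{loops})$ list the numbers of pairs
of the loops in $z+\Lambda_r$, divided by $|\Lambda_r|$. Let $\bar n_r(z)$ be
the sum of all its entries, and $\rho_r(z)$ the sum over loops of length at
least $K_L$. The average of $\rho_r(z)$ over $z$ is $\fm_L^*$. The average of
$V_r(z)$ is the vector $\bar V$ of loop lengths divided by $|\T_L|$.

Let $y$ be uniform on $\T_L$ and independent of $w$. Take a joint limit of
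$(\fm^*_L,\bar V^\downarrow)$, of the configurations around 0 and $y$, and of
the relation $\sim$ on both windows together. Call the first limit
$(\fm,\boldsymbol s)$, and mark quantities of the second window by a prime.
Each window has law $\P$. By Lemma~\ref{lem many},
Theorem~\ref{thm general} applies to it on the event that it has strands.

Let $f(n)=(n+\frac N2)^{-1}$. Proposition~\ref{prop four} and
Lemmas~\ref{lem align} and \ref{lem dens} show that $V^f$ and $(V^f)'$ are
almost surely linearly dependent. If $\rho,\rho'>0$, then \eqref{weights}
shows that $p$ and $p'$ are proportional. Both sum to 1, so they are equal.
In all cases, then, $\rho'V=\rho V'$. In finite volume this says that
\[
\frac{\|\rho_r(y)V_r(0)-\rho_r(0)V_r(y)\|}{1+\bar n_r(0)}\longrightarrow0
\]
in probability, as $L\to\infty$ and then $r\to\infty$. The left side is at
most $2\bar n_r(y)$, so the convergence holds in $L^1$. Averaging over $y$,
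we get $\|\fm_L^*V_r(0)-\rho_r(0)\bar V\|\to0$ in probability. Decreasing
rearrangement is a contraction in $\ell^2$, so
\begin{equation}
\label{local global}
\rho\,\boldsymbol s=\rho\,\fm\,p^\downarrow\quad\text{almost surely}.
\end{equation}
Translation invariance on the torus and uniform integrability also give
\begin{equation}
\label{mean rho}
\E[\rho\,|\,\fm,\boldsymbol s]=\fm.
\end{equation}

Let $g:\R\to[1,2]$ be Lipschitz. A fixed replacement of patterns changes
$\fm^*_L$ by $O(K_L/|\T_L|)$. So $g_L\propto g(\fm^*_L)$ is an admissible
density, and the corresponding limit state is regular. We apply
Theorem~\ref{thm general}(b) to it. With \eqref{local global} and
\eqref{mean rho}, we obtain for bounded measurable $\psi$
\[
\E[g(\fm)\,\fm\,\psi(\boldsymbol s/\fm)]
=\E[g(\fm)\,\rho\,\psi(p^\downarrow)]
=\E[g(\fm)\,\fm]\;\E_{\PD(N/2)}[\psi],
\]
where terms with a vanishing factor $\fm$ or $\rho$ are zero. Thus on
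$\{\fm>0\}$ the conditional law of $\boldsymbol s/\fm$ given $\fm$ is
$\PD(\frac N2)$. On $\{\fm=0\}$ we have $\boldsymbol s=0$, because
$\ell_1\leq\fm^*_L|\T_L|+K_L$. Finally, for each $n$,
\[
\frac1{|\T_L|}\Bigl(\sum_{j\leq n}\ell_j-n\tilde\ell_L\Bigr)\leq\fm_L\leq\fm_L^*.
\]
Since $\sum_js_j=\fm$, this gives $\fm_L^*-\fm_L\to0$ in probability, and (a)
is proved.

(b) Let $P_\eta$ project on the Fourier modes $|k|>\eta$. Integrate the first
bound in \eqref{GD} over a centred Gaussian $h$ with covariance $tP_\eta$,
where $0<t\leq J\inf_{|k|>\eta}\varepsilon(k)$. This gives
\[
\bigl\langle\e^{\frac t2\|P_\eta\varphi\|^2}\bigr\rangle
\leq\prod_{|k|>\eta}\Bigl(1-\frac t{2J\varepsilon(k)}\Bigr)^{-N/2}
\leq\exp\Bigl(\frac{tN}{2J}\sum_{k\neq0}\frac1{\varepsilon(k)}\Bigr).
\]
Hence $\|P_\eta\varphi\|^2/|\T_L|\leq NI_d/J+o(1)$ with probability tending
to 1. By the second bound in \eqref{GD}, the modes $0<|k|\leq\eta$ have
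negligible mean contribution as $L\to\infty$ and then $\eta\to0$.

Let $\bar\varphi$ and $Q$ now be joint limits in law of the averages of
$\varphi_x$ and $\varphi_x\varphi_x^{\mathsf T}-\frac1N\mathrm{Id}$ over the
whole torus. Parseval's identity gives
$|\bar\varphi|^2\geq1-NI_d/J>\frac12$ almost surely. For
$u=\bar\varphi/|\bar\varphi|$ we get
$u\cdot Qu\geq|\bar\varphi|^2-\frac1N>0$, so $Q\neq0$. The function
$O\mapsto\tr(\sA OQO^{\mathsf T})$ is then analytic and not identically zero
on $SO(N)$. By rotation invariance, the limit $\tr(\sA Q)$ of $\sfa_{\T_L}$
has no atom at 0.

Give the loops independent uniform labels $i_\gamma\in\{1,\dots,N\}$, and
define $W_\gamma$ with $D=\T_L$. By Lemma~\ref{lem trace}, the bounded
variables $\sfa_{\T_L}$ and $\sum_\gamma\sA_{i_\gamma i_\gamma}W_\gamma$ have
the same limiting moments, hence the same limit law. Given $w$, the latter
has second moment at most $\sum_\gamma W_\gamma^2\leq\ell_1/|\T_L|$. In a
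joint limit it therefore vanishes on $\{\fm=0\}$. So $\fm>0$ almost surely,
and the convergence in (b) follows from (a).

(c) Pfister's theorem \cite{Pfi} states that, at generic $J$, every
translation-invariant Gibbs state of the XY model is a mixture of rotations
of the state with constant boundary condition. Only one such mixture is
rotation invariant. So the torus and the free box have the same spin limit,
and by \eqref{local} they have the same limit law of $w$. This law is ergodic
by Lemma~\ref{lem free}. Thus $\rho=\E[\tilde n_0]$, which is positive by
Theorem~\ref{thm XY}, and \eqref{mean rho} gives $\fm=\E[\tilde n_0]$.
Finally, the $L^1$ distance from $|\T_L|^{-1}\sum_j\ell_j$ to $\E[n_0]$ is at
most that from $\bar n_r(0)$ to $\E[n_0]$. The latter tends to 0 as
$L\to\infty$ and then $r\to\infty$.
\end{proof}

\end{document}
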